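\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title{Immersed self-similar shrinkers of genus $0$ without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct compact, immersed self-similar shrinkers of genus $0$ in $\mathbb{R}^3$ whose symmetry group is trivial. In particular, a shrinking two-sphere need not be a surface of revolution. More generally, we show that every sufficiently large bipartite graph of bounded diameter is realized by a shrinker, with a nearly round sphere for each vertex and a catenoidal neck for each edge.
\end{abstract}
\maketitle

\section{Introduction}

An immersed surface in $\mathbb{R}^3$ is a self-similar shrinker if its mean curvature and unit normal satisfy $H = \frac{1}{2} \langle x,\nu \rangle$. Equivalently, it is a critical point of the Gaussian area $\mathscr{F} = \int e^{-|x|^2/4}$. By Huisken's monotonicity formula \cite{Huisken}, such surfaces model the singularities of mean curvature flow.

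Brendle \cite{Brendle} proved that a compact, embedded shrinker of genus $0$ is the round sphere of radius $2$. For surfaces of constant mean curvature, Hopf's theorem gives roundness in genus $0$ without any embeddedness assumption. This fails for shrinkers: Drugan \cite{Drugan} found an immersed shrinking sphere which is not round, and Drugan and Kleene \cite{Drugan-Kleene} found infinitely many. These examples, and to our knowledge all known compact shrinkers of genus $0$ in $\mathbb{R}^3$, are surfaces of revolution. One might therefore hope that genus $0$ still forces rotational symmetry, which would reduce the immersed classification problem to an ODE.

We show that genus $0$ forces no symmetry at all. By a symmetry of an immersion $X: M \to \mathbb{R}^3$ we mean an isometry $Q$ of $\mathbb{R}^3$ such that $Q \circ X = X \circ \psi$ for some diffeomorphism $\psi$ of $M$.

\begin{theorem}
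\label{main.theorem}
There is a sequence of immersed self-similar shrinkers in $\mathbb{R}^3$ which are diffeomorphic to $S^2$, have no symmetry other than the identity, and converge to the round sphere of radius $2$ in the Hausdorff sense. The same holds with $S^2$ replaced by the closed orientable surface of any genus $g$.
\end{theorem}

Theorem \ref{main.theorem} comes from a construction in which the combinatorics of the surface can be prescribed.

\begin{theorem}
\label{graph.theorem}
For every $D$ there is a number $m_0$ with the following property. Let $\mathcal{G}$ be a finite, connected, bipartite graph without multiple edges, with diameter at most $D$ and maximal degree $m \geq m_0$. Then there is a compact, orientable, immersed self-similar shrinker in the shell $\{ \, | \, |x|-2 \, | \leq e^{-m/20} \}$ which consists of one radial graph over a perforated sphere for each vertex of $\mathcal{G}$ and one catenoidal neck for each edge of $\mathcal{G}$. Its genus is the first Betti number of $\mathcal{G}$.
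\end{theorem}

These results are more modest than Brendle's theorem, and they fall short of the main open problems about embedded shrinkers. In particular, we do not decide whether an embedded shrinking three-sphere in $\mathbb{R}^4$ must be round (see \cite{Drugan-Lee-Nguyen}), or whether an embedded shrinker with a cylindrical end must be a cylinder (see \cite{Ilmanen}).

Let us describe the closest earlier work. Alencar, Silva Neto, and Zhou \cite{Alencar-SilvaNeto-Zhou} proved a Hopf-type theorem for shrinkers under an additional pointwise hypothesis. Palasek \cite{Palasek} recently found an embedded shrinking torus which, unlike Angenent's \cite{Angenent}, is not a surface of revolution. Joining spheres according to a graph goes back to the work of Kapouleas \cite{Kapouleas1} on surfaces of constant mean curvature, and Traizet \cite{Traizet} used catenoidal necks to build minimal surfaces without symmetry. We describe the sheets by Green's functions of the Jacobi operator. This is the linearized doubling method of Kapouleas \cite{Kapouleas2} and Kapouleas and McGrath \cite{Kapouleas-McGrath}; the latter paper constructs shrinkers of high genus by doubling the round sphere. The idea of finding the sizes and positions of the necks by extremizing a Coulomb-type energy is taken from Chu and Stern \cite{Chu-Stern}, who applied it to doublings in generic metrics. Finally, we use a variational Lyapunov--Schmidt reduction (cf. \cite{Ambrosetti-Malchiodi}). Apart from standard elliptic theory, the proofs below are self-contained.

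The idea of the proof is as follows. A neck of size $\tau$ can only join two sheets whose separation is about $2\tau \log \frac{1}{\tau}$, so about $\log \frac{1}{\tau}$ necks have to cooperate. In a doubling, they all join the same two sheets, and the genus is large. However, it suffices that they share \emph{one} sheet, and this allows the graph to be a tree. In Section \ref{energy}, we show that the near-maximizers of the interaction energy satisfy bounds which are polynomial in $m$, while the necks are exponentially small in $m$. We may therefore lose powers of $m$ in every later estimate. In Sections \ref{approximate}--\ref{reduction}, we reduce the shrinker equation to a finite-dimensional variational problem, which we solve without any nondegeneracy or symmetry assumption. In Section \ref{symmetry}, we choose the graph so that a symmetry must fix $m$ of the necks, and we show that these necks cannot all lie near a plane.

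\section{The interaction energy}
\label{energy}

Let $\mathcal{G}$ be as in Theorem \ref{graph.theorem}, with vertex set $\mathcal{V}$ and edge set $\mathcal{E}$. We write $e \sim f$ if $e$ and $f$ are distinct edges with a common vertex. Throughout, $m$ is large, and $C,c$ denote positive constants which depend only on $D$. We write
\[A \lesssim B \quad \text{or} \quad A = O_*(B) \qquad \text{if} \qquad |A| \leq m^C B.\]
For example, $|\mathcal{E}| \lesssim 1$, and $a \gtrsim 1$ means that $a \geq m^{-C}$.

Since $4$ is not an eigenvalue of $-\Delta$ on the unit sphere $S^2$, there is a unique function $G$ with $(\Delta+4) \, G(\cdot,p) = 2\pi \delta_p$. Integrating this equation shows that $G(\cdot,p)$ has mean value $\frac{1}{8}$. Moreover, $G(x,p) = \gamma(\langle x,p \rangle)$, where $\gamma$ solves Legendre's equation and is smooth on $[-1,1)$. Near $\xi=1$, we have $\gamma(\xi) = \frac{1}{2} P(\xi) \log(1-\xi) + \tilde{P}(\xi)$, where $P,\tilde{P}$ are analytic and $P(1)=1$. In particular, $G$ is bounded from above. Let $y \in \mathbb{C}$ be a stereographic coordinate centered at $p$, so that $g_{S^2} = (1+\frac{r^2}{4})^{-2} |dy|^2$ with $r=|y|$. Then
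\begin{equation}
\label{green}
G(\cdot,p) = \log r + g_0 + O(r^2 \, |\log r|)
\end{equation}
for a constant $g_0$.

Suppose that each edge $e$ is assigned a number $\tau_e>0$ and a point $p_e \in S^2$, with $p_e \neq p_f$ whenever $e \sim f$. We define
\[E(\tau,p) = \sum_e \sum_{f \sim e} \tau_e \tau_f \, G(p_e,p_f) + \sum_e \tau_e^2 \, \Big ( 2 \log \frac{\tau_e}{2} + 2g_0 - 1 \Big )\]
and
\begin{equation}
\label{delta}
\delta_e = \frac{1}{2} \, \frac{\partial E}{\partial \tau_e} = \sum_{f \sim e} \tau_f \, G(p_e,p_f) + 2\tau_e \, \Big ( \log \frac{\tau_e}{2} + g_0 \Big ).
\end{equation}
Note that $E = \sum_e (\tau_e \delta_e - \tau_e^2)$. Let $\mathscr{C}$ be the manifold of all such pairs $(t,p)$ with $|t|^2 = \sum_e t_e^2 = 1$, and let $\Lambda = \sup_{\mathscr{C}} E$. For $(t,p) \in \mathscr{C}$ and $\sigma>0$, we have
\begin{equation}
\label{scaling}
E(\sigma t,p) = \sigma^2 \, (E(t,p) + \log \sigma^2) \leq \sigma^2 \, (\Lambda + \log \sigma^2).
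\end{equation}

\begin{lemma}
\label{size.of.Lambda}
We have $\frac{m}{8} - C \log m \leq \Lambda \leq Cm$.
\end{lemma}

\textbf{Proof.}
The upper bound follows from $G \leq C$ and $\sum_e \sum_{f \sim e} t_e t_f \leq 2m$. For the lower bound, pick a vertex of degree $m$. Let $t_e \to m^{-1/2}$ for the edges at this vertex, and $t_e \to 0$ for all other edges. The average of the limiting energy over all $p \in (S^2)^{\mathcal{E}}$ is $\frac{m-1}{8} - \log m + O(1)$. \\

We put
\[\varepsilon = e^{-\frac{\Lambda+1}{2}}, \qquad \eta = \varepsilon^{\frac{1}{6}}.\]
By Lemma \ref{size.of.Lambda}, $\varepsilon \leq e^{-m/17}$ and $|\log \varepsilon| \lesssim 1$. In particular, every quantity of size $O_*(\eta)$ tends to $0$ faster than any power of $\frac{1}{m}$.

\begin{proposition}
\label{near.maximizers}
Suppose that $(t,p) \in \mathscr{C}$ and $E(t,p) \geq \Lambda - 2\eta^2$. Then $t_e \gtrsim 1$ for all $e$, and $d(p_e,p_f) \gtrsim 1$ whenever $e \sim f$. Moreover, the gradient of $E(\cdot,p)$ along the sphere $\{|t|=1\}$ is $O_*(\eta)$.
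\end{proposition}

\textbf{Proof.}
Fix an edge $e$, and put $\Phi = \sum_{f \sim e} t_f \, G(\cdot,p_f)$ and $S = \sum_{f \sim e} t_f$. Then $\Phi \leq CS$, and $\Phi$ has mean value $\frac{S}{8}$. The terms of $E$ which involve $e$ are
\[2t_e \, \Phi(p_e) + t_e^2 \, \Big ( 2 \log \frac{t_e}{2} + 2g_0 - 1 \Big ).\]

Suppose that $S \geq a$, where $1 \geq a \gtrsim 1$. We claim that $t_e \geq am^{-3}$. If not, we replace $t_e$ by $am^{-2}$ and move $p_e$ to a point where $\Phi \geq \frac{S}{8}$. This increases $E$ by at least
\[S \, \Big ( \frac{a}{4m^2} - \frac{Ca}{m^3} \Big ) - \frac{Ca^2 \log m}{m^4} \geq \frac{a^2}{5m^2}.\]
On the other hand, $|t|^2$ increases by at most $a^2 m^{-4}$. By (\ref{scaling}), the new energy is at most $\Lambda + Ca^2 m^{-3}$. Hence $\frac{a^2}{6m^2} \leq 2\eta^2$, which is false. This proves the claim. Some edge satisfies $t_e \geq |\mathcal{E}|^{-1/2}$, and every other edge is reached from it in at most $D+1$ steps. Therefore $t_e \gtrsim 1$ for all $e$.

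Next, let $f \sim e$ and suppose that $d = d(p_e,p_f) \leq 1$. We have $\Delta \Phi \geq 2\pi t_f \, \delta_{p_f} - CS$ in the sense of distributions. Consequently, the mean value of $\Phi$ over the circle of radius $2d$ about $p_e$ is at least $\Phi(p_e) + t_f \log 2 - CSd^2$. Moving $p_e$ cannot increase $E$ by more than $2\eta^2$. Thus
\[t_f \log 2 - CSd^2 \leq \frac{\eta^2}{t_e},\]
which gives $d \gtrsim 1$.

Finally, the second derivatives of $E(\cdot,p)$ on $\{|t|=1\}$ are $O_*(1)$ in a ball of radius $\gtrsim 1$ about $t$. Since $E \leq \Lambda$ on this ball, the gradient bound follows from Taylor's formula. \\

On $\mathscr{C}$ we define $\mu = \Lambda - E \geq 0$. By Proposition \ref{near.maximizers}, the set $\{\mu \leq \eta^2\}$ is compact, and $\mu$ vanishes somewhere. Our parameter space is
\[\mathscr{P} = \{(t,p,\lambda) \in \mathscr{C} \times \mathbb{R}: \mu(t,p) \leq \eta^2, \ |\lambda| \leq \eta\}.\]
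To a point of $\mathscr{P}$ we associate the neck sizes $\tau = \sigma t$, where $\sigma^2 = \varepsilon^2 e^{\mu+\lambda}$. We may use either $(t,p,\lambda)$ or $(\tau,p)$ as coordinates. All constructions below extend to an open neighborhood of $\mathscr{P}$.

\begin{corollary}
\label{parameters}
On $\mathscr{P}$, we have $\varepsilon \lesssim \tau_e \leq 2\varepsilon$, $\delta_e = O_*(\varepsilon \eta)$, and
\[\sum_e \tau_e \delta_e = \sigma^2 \lambda, \qquad E(\tau,p) = \varepsilon^2 \, \Big ( -1 - \mu + \frac{\lambda^2}{2} + O(\eta^3) \Big ).\]
\end{corollary}

\textbf{Proof.}
The definition of $\sigma$ gives $E(t,p) + \log \sigma^2 = \lambda-1$. By (\ref{scaling}), we have $E(\tau,p) = \sigma^2 (\lambda-1)$, and the radial derivative of $E(\cdot,p)$ at $\tau$ is $2\sigma\lambda$. The tangential derivatives are $O_*(\sigma \eta)$ by Proposition \ref{near.maximizers}. All assertions follow.

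\section{The approximate solution}
\label{approximate}

We identify $\mathbb{R}^3 \setminus \{0\}$ with $S^2 \times \mathbb{R}$ by writing $x = 2e^z \omega$. Then $e^{-|x|^2/4} |dx|^2$ is a constant multiple of the metric
\[\bar{g} = w(z) \, (g_{S^2} + dz^2), \qquad w(z) = \exp(1+2z-e^{2z}) = 1 - 2z^2 + O(z^3).\]
Thus minimal surfaces for $\bar{g}$ are self-similar shrinkers.

We first record some facts about the catenoid $(\cosh s \, e^{i\theta},s) \in \mathbb{C} \times \mathbb{R}$. Its unit normal is $\nu = (-\sech s \, e^{i\theta},\tanh s)$, and its Jacobi operator is a multiple of
\[L = \partial_s^2 + \partial_\theta^2 + 2 \sech^2 s.\]
The functions $\tanh s$ and
\[J_0 = s \tanh s - 1, \qquad J_1 = -\sech s \, \cos \theta, \qquad J_2 = -\sech s \, \sin \theta\]
lie in the kernel of $L$. They are the normal components of the vertical translation, the dilation, and the two horizontal translations.

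\begin{lemma}
\label{zeta}
There is a smooth even function $\zeta(s)$ such that $\zeta = |\tanh s|$ for $|s| \geq 2$ and $\int_{\mathbb{R}} \zeta \, L\zeta \, ds = 0$.
\end{lemma}

\textbf{Proof.}
Let $\zeta_0 = \beta \, |\tanh s|$, where $\beta$ is smooth and even, vanishes near $0$, and equals $1$ for $|s| \geq 1$. Then $\int \zeta_0 L\zeta_0 = -\int (\beta')^2 \tanh^2 s < 0$. Since $J_0$ has two zeros in $(-2,2)$, there is an even function $\zeta_1 \in C_c^\infty(-2,2)$ with $\int \zeta_1 L\zeta_1 > 0$. By the intermediate value theorem, we can take $\zeta = \zeta_0 + a\zeta_1$ for some $a>0$. \\

Fix an even function $\beta_0 \in C_c^\infty(-2,2)$ with $\int \beta_0 \sech s \, ds = 4$, and put
\[Z_0 = L\zeta, \qquad Z_1 = \beta_0 \cos \theta, \qquad Z_2 = \beta_0 \sin \theta.\]
These functions vanish for $|s| \geq 2$. Integration by parts gives $\int J_0 \, L\zeta \, ds = -2$. Hence, integrating over $\mathbb{R} \times S^1$, we obtain
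\begin{equation}
\label{orthogonality}
\int Z_j J_k = \begin{cases} -4\pi & \text{if $j=k$} \\ 0 & \text{if $j \neq k$,} \end{cases} \qquad \int Z_j \tanh s = \int Z_j \, \zeta = 0.
\end{equation}
The last identity is the purpose of Lemma \ref{zeta}. We also fix a rotationally invariant vector field $N_0$ along the catenoid such that $\langle N_0,\nu \rangle = 1$ everywhere, $N_0 = \nu$ for $|s| \leq 2$, and $N_0 = \coth s \, \partial_z$ for $|s| \geq 3$.

Now fix a point of $\mathscr{P}$. Since $\mathcal{G}$ is bipartite, we can choose signs $\kappa_v = \pm 1$ so that adjacent vertices have opposite signs. Near $p_e$, we use a stereographic coordinate $y = re^{i\theta}$ centered at $p_e$. There is a radius $r_1 \gtrsim 1$, independent of the point of $\mathscr{P}$, such that the disks $\{r \leq 2r_1\}$ about $p_e$ and $p_f$ are disjoint whenever $e \sim f$.

For each vertex $v$, let $M_v$ be a copy of $S^2$ from which the disks $\{r < \tau_e\}$, $e \ni v$, have been removed. For each edge $e = \{v,v'\}$, we glue $M_v$ to $M_{v'}$ along the circle $\{r = \tau_e\}$, which we call the waist of $e$. Near the waist we use the coordinates $(s,\theta)$, where $r = \tau_e \cosh s$ and $s$ has sign $\kappa_v$ on $M_v$. The result is a closed, connected surface $M$ with Euler characteristic $2|\mathcal{V}|-2|\mathcal{E}|$. We write $Z_{e,j}$ for the function $Z_j$ on the neck $e$, extended by $0$.

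Let $u_v = \sum_{e \ni v} \tau_e \, G(\cdot,p_e)$. By (\ref{green}), we have $u_v = \tau_e \log r + a_{v,e} + O_*(\varepsilon r)$ near $p_e$, where
\[a_{v,e} = \tau_e g_0 + \sum_{f \ni v, \, f \neq e} \tau_f \, G(p_e,p_f).\]
Here and below, such expansions may be differentiated with respect to $\log r$ and $\theta$. For $e = \{v,v'\}$, put $h_e = \frac{1}{2} (\kappa_v a_{v,e} + \kappa_{v'} a_{v',e})$. By (\ref{delta}), we have $a_{v,e} + a_{v',e} = \delta_e + 2\tau_e \log \frac{2}{\tau_e}$. Therefore,
\begin{equation}
\label{matching}
u_v = \kappa_v h_e + \tau_e |s| + \frac{\delta_e}{2} + O_* \Big ( \varepsilon r + \frac{\varepsilon^3}{r^2} \Big )
\end{equation}
on the region where $|s| \geq 3$ and $r \leq r_1$.

Fix a cutoff function $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$, and write $\chi_a = \chi(r/\varepsilon^a)$ on each neck. We define an immersion $X: M \to S^2 \times \mathbb{R}$ and a transverse vector field $N$ as follows. On the part $\{r \leq \varepsilon^{1/2}\}$ of the neck $e$, we put
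\[X = (\tau_e \cosh s \, e^{i\theta},h_e+\tau_e s) + \frac{\delta_e}{2} \, \zeta N_0, \qquad N = N_0\]
in the coordinates $(y,z)$. For $|s| \geq 3$, the last term in $X$ is a vertical translation by $\pm \frac{\delta_e}{2}$. On the rest of $M_v$, we let $X$ be the graph of the function
\[z = \kappa_v \, \Big [ \chi_{1/2} \, \Big ( \kappa_v h_e + \tau_e |s| + \frac{\delta_e}{2} \Big ) + (1-\chi_{1/2}) \, u_v \Big ],\]
and we put $N = \chi_{1/2} N_0 + (1-\chi_{1/2}) \, \kappa_v \partial_z$. The existence of $N$ shows that $M$ is orientable. Its genus is $|\mathcal{E}|-|\mathcal{V}|+1$.

Let $\rho$ be a function on $M$ which equals $r/(1+\frac{r^2}{4})$ where $r \leq \frac{r_1}{2}$, equals $r_1$ outside the disks $\{r<r_1\}$, and interpolates radially in between. Let $\hat{g}$ be the metric $\chi_{1/2} \, (ds^2+d\theta^2) + (1-\chi_{1/2}) \, \rho^{-2} g_{S^2}$. It has uniformly bounded geometry and area $O_*(1)$. We write $\|\cdot\|_k$ for the $C^{k,\frac{1}{2}}$-norm of $\hat{g}$, and all integrals over $M$ are taken with respect to $\hat{g}$.

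For a small function $\varphi$, let $\mathscr{A}(\varphi)$ be the $\bar{g}$-area of $X+\varphi N$, where the sum is formed in the coordinates $(y,z)$. We define the Euler--Lagrange operator $\mathscr{H}$ by
\[\frac{d}{dk} \mathscr{A}(\varphi+k\psi) \Big |_{k=0} = -\int_M \mathscr{H}(\varphi) \, \psi.\]
Finally, we write $\mathscr{H}(\varphi) = \mathscr{H}(0) + \mathscr{L}\varphi + \mathscr{Q}(\varphi)$, where the elliptic operator $\mathscr{L}$ is the linearization at $0$.

\begin{proposition}
\label{errors}
The following estimates hold uniformly on $\mathscr{P}$.
\begin{itemize}
\item[(i)] $\|\mathscr{H}(0) - \frac{1}{2} \sum_e \delta_e Z_{e,0}\|_0 \lesssim \varepsilon \eta^2$.
\item[(ii)] Up to errors in the coefficients of $\|\cdot\|_0$-norm $O_*(\eta)$, the operator $\mathscr{L}$ equals $L$ on the regions $\{r \leq 2\varepsilon^{1/4}\}$, and it equals $\rho^2 (\Delta+4)$ outside the regions $\{r < \varepsilon^{3/4}\}$.
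\item[(iii)] If $\|\varphi\|_2,\|\psi\|_2 \leq \varepsilon\eta$, then $\|\mathscr{Q}(\varphi)-\mathscr{Q}(\psi)\|_0 \lesssim \eta \, \|\varphi-\psi\|_2$.
\end{itemize}
\end{proposition}

\textbf{Proof.}
Consider a unit $\hat{g}$-ball in the region $\{r \leq 2\varepsilon^{1/4}\}$, and dilate the coordinates $(y,z-h_e)$ by the value of $\frac{1}{r}$ at its center. The rescaled ambient metric differs from the Euclidean metric by $O_*(r^2)$ in $C^4$. The rescaled immersion $X$ and the field $N$ differ from a catenoid and its field $N_0$ by $O_*(\eta)$ in $C^4$. The second variation of the area of a minimal surface depends only on the normal part of the variation, and $\langle N_0,\nu \rangle = 1$. This gives the first half of (ii).

On $\{r \leq \varepsilon^{1/2}\}$, replacing $\bar{g}$ by the Euclidean metric changes $\mathscr{H}(0)$ by $O_*(r^3) = O_*(\varepsilon^{3/2})$. The Euclidean expression vanishes for $|s| \geq 3$, and it equals $\frac{\delta_e}{2} L\zeta + O(\delta_e^2/\tau_e)$ for $|s| \leq 3$. Since $\varepsilon\eta^2 = \varepsilon^{4/3}$, this proves (i) on $\{r \leq \varepsilon^{1/2}\}$.

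The graph of a function $z$ over a domain in $S^2$ has area $\int w(z) W$, where $W = \sqrt{1+|\nabla z|^2}$. The associated Euler--Lagrange expression is
\[\text{\rm div} \Big ( \frac{w(z) \nabla z}{W} \Big ) - w'(z) W = (\Delta+4) z + O \big ( z^2 + |z| \, |\nabla z|^2 + (z^2+|\nabla z|^2) \, |\nabla^2 z| \big ).\]
Outside the regions $\{r<\varepsilon^{3/4}\}$, the height of $X$ satisfies $\rho^k |\nabla^k z| \lesssim \varepsilon$ for $k \leq 4$. After multiplication by $\rho^2$, the remainder is therefore $O_*(\varepsilon^2+\varepsilon^3\rho^{-2})$, and its linearization has coefficients of size $O_*(\varepsilon+\varepsilon^2\rho^{-2})$. The same bounds hold for the first derivatives with respect to $\hat{g}$. Moreover, $N$ and $\hat{g}$ differ from $\kappa_v \partial_z$ and $\rho^{-2} g_{S^2}$ by $O_*(\varepsilon^2 \rho^{-2})$. This gives the second half of (ii). Outside the regions $\{r<\varepsilon^{1/2}\}$, the height of $X$ is $\kappa_v u_v + O_*(\varepsilon^{3/2})$ by (\ref{matching}). As $(\Delta+4) u_v = 0$, this completes the proof of (i).

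Finally, on each unit $\hat{g}$-ball, $\rho^{-1} \mathscr{H}(\varphi)$ is a smooth function of position and of the $2$-jet of $\rho^{-1} \varphi$, with uniform bounds as long as this jet is small. Since $\rho \gtrsim \varepsilon$, Taylor's formula gives (iii). \\

\begin{proposition}
\label{area}
We have $\mathscr{A}(0) = 4\pi |\mathcal{V}| + \pi E(\tau,p) + O_*(\varepsilon^2\eta^3)$.
\end{proposition}

\textbf{Proof.}
Put $r_0 = \varepsilon^{1/2} = \eta^3$. We compute by how much the area of each piece exceeds the area of the corresponding part of the $|\mathcal{V}|$ unit spheres.

On the part of $M_v$ outside the disks $\{r<r_0\}$, the excess is
\[\frac{1}{2} \int (|\nabla u_v|^2 - 4u_v^2) + O_*(\varepsilon^2 r_0) = -\pi \sum_{e \ni v} \tau_e \, (\tau_e \log r_0 + a_{v,e}) + O_*(\varepsilon^2 r_0),\]
where we have integrated by parts on $S^2$. Summing over $v$, we find that each edge contributes
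\begin{equation}
\label{outer.area}
-2\pi\tau_e^2 \log \frac{2r_0}{\tau_e} - \pi \tau_e \delta_e.
\end{equation}

On the neck $\{r \leq r_0\}$, the excess differs by $O_*(\varepsilon^3)$ from the Euclidean area minus $2\pi r_0^2$. Indeed, for $|s| \geq 3$ the two excess integrands with respect to $dy$ differ by $O(z^2+r^2|\nabla z|^2) = O_*(\varepsilon^2)$, and the remaining part contributes $O_*(\varepsilon^4)$ to the difference. Let $a(k)$ denote the Euclidean area of the neck when $\frac{\delta_e}{2}$ is replaced by $k$. A direct calculation gives
\[a(0) = 2\pi r_0^2 + 2\pi\tau_e^2 \log \frac{2r_0}{\tau_e} - \pi\tau_e^2 + O(\varepsilon^3).\]
Each boundary circle has vertical flux $2\pi\tau_e$, independently of $k$. The first variation formula and Lemma \ref{zeta} imply
\[a'(k) = 4\pi\tau_e - k \int \zeta L\zeta + O(k^2/\tau_e) = 4\pi\tau_e + O(k^2/\tau_e).\]
Hence $a(\frac{\delta_e}{2}) = a(0) + 2\pi\tau_e\delta_e + O_*(\varepsilon^2\eta^3)$. Adding (\ref{outer.area}), we see that the edge $e$ contributes $\pi (\tau_e\delta_e-\tau_e^2)$ in total. The sum of these terms is $\pi E$.

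\section{The linear estimate}
\label{linear}

\begin{proposition}
\label{linear.estimate}
Given $f \in C^{0,\frac{1}{2}}(M)$ and numbers $b_{e,j}$, there is a unique pair $(\varphi,(c_{e,j}))$ such that
\[\mathscr{L}\varphi = f + \sum_{e,j} c_{e,j} Z_{e,j}, \qquad \int_M \varphi \, Z_{e,j} = b_{e,j}.\]
Moreover, $\|\varphi\|_2 + \max |c_{e,j}| \lesssim \|f\|_0 + \max |b_{e,j}|$.
\end{proposition}

\textbf{Proof.}
We normalize so that $\|f\|_0 + \max |b_{e,j}| = 1$. It suffices to construct $(\varphi,(c_{e,j}))$, linear in the data and of size $O_*(1)$, which solves the second equation exactly and the first up to an error $O_*(\eta)$. Indeed, a Neumann series then gives an exact solution. The system is Fredholm of index $0$, so surjectivity implies uniqueness.

\textit{Step 1: The necks.} For each $e$, we regard $f_e = \chi_{1/2} f$ as a function on $\mathbb{R} \times S^1$. It is supported in $\{|s| \leq S\}$, where $\tau_e \cosh S = 2\varepsilon^{1/2}$. Note that $S \lesssim 1$. We solve
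\[L\varphi_e = f_e + c_{e,1} Z_1 + c_{e,2} Z_2\]
by separating the Fourier modes in $\theta$.

On the modes of order at least $2$, the operator $-L$ is coercive, so there is a solution in $H^1$. If $q(s)$ denotes the square of its $L^2(S^1)$-norm, then $q'' \geq 3q-C$ everywhere and $q'' \geq 4q$ for $|s| \geq S$. By the maximum principle, $q \leq C \min\{1,e^{2(S-|s|)}\}$.

On the modes of order $1$, we choose $c_{e,1},c_{e,2}$ so that the right hand side is orthogonal to $J_1$ and $J_2$. If $F(s)$ is the resulting coefficient of $\cos\theta$ or $\sin\theta$, then
\[\sech s \int_0^s \cosh^2 \xi \int_{-\infty}^\xi F(\xi') \sech \xi' \, d\xi' \, d\xi\]
is a solution of the corresponding ODE. The inner integral is $O(e^{-|\xi|})$ and vanishes for $|\xi| \geq S$. So this solution is $O(\min\{1,e^{S-|s|}\})$.

On the mode of order $0$, we use variation of constants with the fundamental system $\tanh s$, $J_0$. The coefficients are $O(S^2)$, and they are constant on each component of $\{|s| \geq S\}$.

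By (\ref{orthogonality}), we can add multiples of $J_0,J_1,J_2$ so that $\int \varphi_e Z_j = b_{e,j}$. By interior elliptic estimates, $\varphi_e$ has $C^{2,\frac{1}{2}}$-norm $O_*(1)$ on $\{r \leq 2\varepsilon^{1/4}\}$. On the end which belongs to the vertex $v$, we have
\begin{equation}
\label{inner.expansion}
\varphi_e = B_{v,e} \log r + A_{v,e} + O_*(\varepsilon^{1/2}/r) \qquad \text{for $4\varepsilon^{1/2} \leq r \leq 1$,}
\end{equation}
with constants $A_{v,e},B_{v,e} = O_*(1)$.

\textit{Step 2: The spheres.} Let $f_v$ be the restriction of $f-\sum_e f_e$ to $M_v$, extended by $0$ to $S^2$. We define
\[\varphi_v = \frac{1}{2\pi} \int_{S^2} G(\cdot,\omega) \, \rho(\omega)^{-2} f_v(\omega) \, d\omega + \sum_{e \ni v} B_{v,e} \, G(\cdot,p_e).\]
Then $\rho^2(\Delta+4)\varphi_v = f_v$ away from the points $p_e$. The integral is $O_*(1)$, since $|\log \varepsilon| \lesssim 1$. Schauder estimates give $\|\varphi_v\|_2 \lesssim 1$ outside the regions $\{r<\varepsilon^{3/4}\}$. The integral solves the homogeneous equation on each disk $\{r<\varepsilon^{1/2}\}$. Using interior estimates and (\ref{green}), we obtain
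\begin{equation}
\label{outer.expansion}
\varphi_v = B_{v,e} \log r + A_{v,e}' + O_*(r/\varepsilon^{1/2}) \qquad \text{for $r \leq \tfrac{1}{2}\varepsilon^{1/2}$,}
\end{equation}
with $A_{v,e}' = O_*(1)$.

\textit{Step 3: Matching.} On the two ends of the cylinder, the functions $\tanh s$ and $\zeta$ tend to $(1,-1)$ and $(1,1)$, respectively. By adding multiples of them to $\varphi_e$, we can arrange that $A_{v,e} = A_{v,e}'$ on both ends. This adds a term $c_{e,0} Z_0$ to $L\varphi_e$. It changes neither the constants $B_{v,e}$ nor, by (\ref{orthogonality}), the integrals $\int \varphi_e Z_j$.

We put $\varphi = \varphi_e$ on $\{r \leq \varepsilon^{3/4}\}$, and $\varphi = \varphi_v$ outside the regions $\{r < 2\varepsilon^{1/4}\}$. On each annulus in between, we write $\ell = B_{v,e} \log r + A_{v,e}$ and put
\[\varphi = \ell + \chi_{1/4} \, (\varphi_e-\ell) + (1-\chi_{3/4}) \, (\varphi_v-\ell).\]
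On this annulus, the operators $\mathscr{L}$, $L$, and $\rho^2(\Delta+4)$ all agree with $(r\partial_r)^2+\partial_\theta^2$ up to $O_*(\eta)$, and the latter operator annihilates $\ell$. By (\ref{inner.expansion}) and (\ref{outer.expansion}), the terms in which a derivative falls on a cutoff function are $O_*(\varepsilon^{1/4})$. Using Proposition \ref{errors}(ii) on the rest of $M$, we conclude that $\|\mathscr{L}\varphi - f - \sum c_{e,j} Z_{e,j}\|_0 \lesssim \eta$. \\

\begin{corollary}
\label{nonlinear}
For each point of $\mathscr{P}$, there is a unique pair $(\varphi,(c_{e,j}))$ with $\|\varphi\|_2 \leq \varepsilon\eta$ and
\[\mathscr{H}(\varphi) = \sum_{e,j} c_{e,j} Z_{e,j}, \qquad \int_M \varphi \, Z_{e,j} = 0.\]
It depends smoothly on the parameters, and
\[\|\varphi\|_2 + \Big | c_{e,0} - \frac{\delta_e}{2} \Big | + |c_{e,1}| + |c_{e,2}| \lesssim \varepsilon\eta^2.\]
\end{corollary}

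\textbf{Proof.}
Let $R = \mathscr{H}(0) - \frac{1}{2} \sum_e \delta_e Z_{e,0}$. Given $\varphi$ with $\|\varphi\|_2 \leq \varepsilon\eta$, we apply Proposition \ref{linear.estimate} with $f = -R-\mathscr{Q}(\varphi)$ and $b_{e,j}=0$. By Proposition \ref{errors}, the resulting map has values of size $O_*(\varepsilon\eta^2)$ and Lipschitz constant $O_*(\eta)$. Its fixed point is the desired solution.

For nearby parameters, we can identify the surfaces $M$ by a smooth family of diffeomorphisms which preserve the coordinates $(s,\theta)$ on the regions $\{|s| \leq 3\}$. Smooth dependence then follows from the implicit function theorem. Note that the span of $Z_{e,1}$ and $Z_{e,2}$, and hence the solution $\varphi$, does not depend on the choice of the angle $\theta$.

\section{Proof of Theorem \ref{graph.theorem}}
\label{reduction}

Let $\varphi$ be given by Corollary \ref{nonlinear}. Then $F = \mathscr{A}(\varphi)$ is a smooth function of the parameters.

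\begin{proposition}
\label{reduced.functional}
On $\mathscr{P}$, we have
\begin{align}
F &= 4\pi|\mathcal{V}| + \pi\varepsilon^2 \, \Big ( -1 - \mu + \frac{\lambda^2}{2} + O_*(\eta^3) \Big ), \label{value} \\
\frac{\partial F}{\partial \lambda} &= \pi\sigma^2\lambda + O_*(\varepsilon^2\eta^2). \label{slope}
\end{align}
At a critical point of $F$, all the numbers $c_{e,j}$ vanish.
\end{proposition}

\textbf{Proof.}
For $0 \leq k \leq 1$, we have $\|\mathscr{H}(k\varphi)\|_0 \lesssim \varepsilon\eta$. Since $\|\varphi\|_2 \lesssim \varepsilon\eta^2$, it follows that $F - \mathscr{A}(0) = O_*(\varepsilon^2\eta^3)$. Now (\ref{value}) follows from Proposition \ref{area} and Corollary \ref{parameters}.

Next, consider a path of parameters with velocity $(\dot{\tau},\dot{p})$ of length $1$. Then $\dot{h}_e,\dot{\delta}_e = O_*(1)$. We carry the coordinate $y$ along with $p_e$ by parallel transport. The surface $X+\varphi N$ is minimal outside the regions $\{|s| \leq 2\}$, so only these regions contribute to $\dot{F}$. There, the velocity of $X+\varphi N$ in the coordinates $(y,z)$ is
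\[\dot{\tau}_e \, (\cosh s \, e^{i\theta},s) + (\dot{p}_e,\dot{h}_e) + \frac{\dot{\delta}_e}{2} \, \zeta \nu + O(\varepsilon) + \dot{\varphi} \, \nu.\]
The tangent planes of $X+\varphi N$ are within $O_*(\eta)$ of those of the catenoid. Modulo tangent vectors, the velocity is therefore
\[\Big ( \dot{\tau}_e J_0 + \dot{p}_{e,1} J_1 + \dot{p}_{e,2} J_2 + \dot{h}_e \tanh s + \frac{\dot{\delta}_e}{2} \, \zeta + O_*(\eta) + \dot{\varphi} \Big ) \, N.\]
The error term does not involve $\dot{\varphi}$, because $N=\nu$ on this region. Differentiating the constraint in Corollary \ref{nonlinear} gives $\int \dot{\varphi} \, Z_{e,j} = 0$. Hence, by (\ref{orthogonality}),
\begin{equation}
\label{derivative}
\dot{F} = 4\pi \sum_e (c_{e,0} \, \dot{\tau}_e + c_{e,1} \, \dot{p}_{e,1} + c_{e,2} \, \dot{p}_{e,2}) + O_*(\eta) \max |c_{e,j}|.
\end{equation}
At a critical point, this gives $\max |c_{e,j}| \lesssim \eta \max |c_{e,j}|$, so all $c_{e,j}$ vanish. Finally, the vector $\frac{\partial}{\partial \lambda}$ corresponds to $\dot{\tau} = \frac{\tau}{2}$ and $\dot{p}=0$, and has length $O(\varepsilon)$. Using (\ref{derivative}) and Corollary \ref{nonlinear}, we obtain $\frac{\partial F}{\partial \lambda} = \pi \sum_e \tau_e\delta_e + O_*(\varepsilon^2\eta^2)$. By Corollary \ref{parameters}, this is (\ref{slope}). \\

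\begin{proposition}
\label{critical.point}
The function $F$ has a critical point in $\mathscr{P}$.
\end{proposition}

\textbf{Proof.}
Suppose not. Let $f = 1 + \frac{F-4\pi|\mathcal{V}|}{\pi\varepsilon^2}$. By (\ref{value}), we have $|f + \mu - \frac{\lambda^2}{2}| \leq \frac{\eta^2}{10}$. We fix a product metric on $\mathscr{C} \times \mathbb{R}$ and consider the vector field $-\beta(f) \nabla f$, where $\beta \geq 0$ is smooth, vanishes on $(-\infty,-\frac{\eta^2}{3}]$, and equals $1$ on $[-\frac{\eta^2}{4},\infty)$.

This vector field vanishes near $\mathscr{P} \cap \{\mu = \eta^2\}$. By (\ref{slope}), it points inward along $\{\lambda = \pm\eta\}$ wherever it is nonzero. Hence its forward flow $\Theta_k$ maps $\mathscr{P}$ into itself. Since $\mathscr{P}$ is compact and contains no critical point, there is a time $T$ such that $f \leq -\frac{\eta^2}{4}$ on $\Theta_T(\mathscr{P})$. In particular, $\mu>0$ on $\Theta_T(\mathscr{P})$.

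Let $\vartheta_k(t,p)$ be the $\mathscr{C}$-component of $\Theta_k(t,p,0)$ if $\mu(t,p) \leq \eta^2$, and let $\vartheta_k(t,p) = (t,p)$ otherwise. This is a compactly supported homotopy of maps $\mathscr{C} \to \mathscr{C}$ which starts at the identity. Thus $\vartheta_T$ has degree $1$, and is surjective. On the other hand, its image misses the nonempty set $\{\mu=0\}$. This is a contradiction. \\

At a critical point of $F$, we have $\mathscr{H}(\varphi)=0$. So $X+\varphi N$ is a smooth, immersed self-similar shrinker with the structure described in Theorem \ref{graph.theorem}. Its height satisfies $|z| \lesssim \varepsilon \leq e^{-m/17}$, so it lies in the required shell. This proves Theorem \ref{graph.theorem}.

\section{Proof of Theorem \ref{main.theorem}}
\label{symmetry}

Fix $g \geq 0$, and let $m$ be large. For $1 \leq i \leq m$, we choose a connected, bipartite, rooted graph $\mathcal{B}_i$ with exactly $i$ edges, in which every vertex has distance at most $2$ from the root and degree at most $2\sqrt{m}$. For $4 \leq i \leq g+3$, we take a quadrilateral with $i-4$ pendant edges attached to the root. For all other $i$, we take a tree. Let $\mathcal{G}$ be obtained by joining a new vertex to the root of each $\mathcal{B}_i$ by an edge $e_i$. Then $\mathcal{G}$ is bipartite, and has diameter at most $6$, maximal degree $m$, and first Betti number $g$.

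Let $M$ be the shrinker constructed from $\mathcal{G}$ in Section \ref{reduction}, and let $(t,p,\lambda) \in \mathscr{P}$ be its parameters. We abbreviate $t_i = t_{e_i}$ and $p_i = p_{e_i}$.

\begin{proposition}
\label{fixed.necks}
Every symmetry $Q$ of $M$ belongs to $O(3)$ and satisfies $|Qp_i-p_i| \lesssim \varepsilon^{1/2}$ for $1 \leq i \leq m$.
\end{proposition}

\textbf{Proof.}
Comparing the shrinker equations for $M$ and $Q(M)$ gives $\langle Q(0),\nu \rangle = 0$ on $M$. Since $M$ is compact, $Q(0)=0$.

The diffeomorphism $\psi$ associated with $Q$ is an isometry of the induced metric, and it preserves the set $U = \{|A| > \varepsilon^{-1/2}\}$, where $A$ is the second fundamental form. On each waist we have $|A| \geq \frac{c}{\varepsilon}$. Outside the regions $\{r<\varepsilon^{1/2}\}$, we have $|A| \lesssim 1 + \varepsilon\rho^{-2} \lesssim 1$. Hence $U$ is a union of sets $U_e$, where $U_e$ contains the waist of $e$ and lies in the part $\{r<\varepsilon^{1/2}\}$ of that neck. These sets have intrinsic diameter $O_*(\varepsilon^{1/2})$, and their mutual intrinsic distances are $\gtrsim 1$. Therefore $\psi$ permutes them.

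For distinct edges $e$ and $f$, we have $e \sim f$ if and only if $U_e$ and $U_f$ can be joined by a path which avoids the rest of $U$. So the induced permutation of $\mathcal{E}$ preserves the relation $\sim$. The edges $e_1,\ldots,e_m$ are the only ones with at least $m-1$ neighbors, so they are permuted among themselves. Exactly $i$ of the remaining edges can be reached from $e_i$ by a chain of remaining edges. Consequently, $\psi(U_{e_i}) = U_{e_i}$ for each $i$. As the image of $U_{e_i}$ lies within $O_*(\varepsilon^{1/2})$ of the point $2p_i$, the assertion follows. \\

\begin{proposition}
\label{not.planar}
There is no unit vector $a \in \mathbb{R}^3$ such that $|\langle a,p_i \rangle| \leq \eta$ for $1 \leq i \leq m$.
\end{proposition}

\textbf{Proof.}
Suppose that such a vector exists. Let $\bar{p}_i$ be the point closest to $p_i$ on the great circle orthogonal to $a$. All vertices but one have degree $O(\sqrt{m})$. Hence Lemma \ref{size.of.Lambda} gives
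\[\frac{m}{9} \leq E(t,p) \leq C \, \Big ( \sum_{i=1}^m t_i \Big )^2 + C\sqrt{m},\]
and so $\sum_i t_i \geq c\sqrt{m}$. Since $\sum_i t_i^2 \leq 1$, it follows that, for a smaller constant $c$, at least $cm$ of the numbers $t_i$ exceed $cm^{-1/2}$. Among these, we can find $i \neq j$ with $d(\bar{p}_i,\bar{p}_j) \leq \frac{C}{m}$.

Let $\alpha = \cos \frac{1}{m}$ and $q = \alpha \, \bar{p}_i + \sin \frac{1}{m} \, a$. By the description of $\gamma$ in Section \ref{energy}, we have $-\xi\gamma'(\xi) \geq \frac{1}{4(1-\xi)} - C$ for $-1 \leq \xi < 1$. For $k \neq i$, we write $\xi_k = \langle \bar{p}_i,\bar{p}_k \rangle$ and obtain
\begin{align*}
G(q,\bar{p}_k) - G(\bar{p}_i,\bar{p}_k)
&= -\int_\alpha^1 \xi_k \, \gamma'(b\xi_k) \, db \\
&\geq \int_\alpha^1 \Big ( \frac{1}{4(1-b\xi_k)} - C \Big ) \, db.
\end{align*}
The last integrand is at least $-C$ for all $k$, and at least $cm^2$ for $k=j$. Therefore,
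\[\sum_{k \neq i} t_k \, (G(q,\bar{p}_k) - G(\bar{p}_i,\bar{p}_k)) \geq (1-\alpha) \, (cm^{3/2} - Cm^{1/2}) \geq cm^{-1/2}.\]
All distances in this sum are $\gtrsim 1$. Replacing the points $\bar{p}_k$ by $p_k$ thus changes it by $O_*(\eta)$.

We now apply a rotation which takes $p_i$ to $q$ to the point $p_i$ and to all points $p_e$ with $e$ in $\mathcal{B}_i$, and we keep all other points fixed. The only terms of $E$ that change are those which couple $e_i$ to the edges $e_k$. So $E$ increases by at least $2t_i \, (cm^{-1/2} - O_*(\eta)) \geq \frac{c}{m}$. This is impossible, since $E(t,p) \geq \Lambda-\eta^2$. \\

Suppose now that $M$ has a symmetry $Q$ other than the identity. After replacing $Q$ by a suitable power, we may assume that $Q-I$ has operator norm at least $1$. Choose a unit vector $b$ such that $a = (Q-I)^T b$ satisfies $|a| \geq 1$. Proposition \ref{fixed.necks} gives
\[|\langle a,p_i \rangle| = |\langle b,Qp_i-p_i \rangle| \lesssim \varepsilon^{1/2} = \eta^3\]
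for $1 \leq i \leq m$. This contradicts Proposition \ref{not.planar}. Hence $M$ is a compact, orientable shrinker of genus $g$ with no nontrivial symmetry. As $m \to \infty$, these surfaces converge to the round sphere in the Hausdorff sense. This proves Theorem \ref{main.theorem}.

\end{document}
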